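# Reconstructing motivic homotopy theory from finite correspondences: integral coefficients and arbitrary bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garkusha proved that $SH(k)_{\mathbb Q}$ is the category of rational Milnor–Witt motives when $k$ is an infinite perfect field of characteristic not 2. We prove an integral form of this theorem: Milnor–Witt motives are modules over Milnor–Witt motivic cohomology, with no prime inverted. The same proof identifies Voevodsky's motives with modules over his Eilenberg–Mac Lane spectrum, integrally, over any noetherian base of finite dimension. We also reconstruct $SH(S)_{\mathbb Q}$ from finite Milnor–Witt correspondences over every such base, and give sharp bounds on the primes that must be inverted in Garkusha's theorem.

## 1. Introduction

All base schemes are noetherian of finite Krull dimension.

Let $k$ be an infinite perfect field of exponential characteristic $e\ne2$, and let $H\tilde{\mathbb Z}$ be the Milnor–Witt motivic cohomology spectrum. Garkusha's Reconstruction Theorem [Ga, Thm. 5.5] states that
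$$SH(k)_{\mathbb Q}\simeq DM_{MW}(k)_{\mathbb Q}.$$
He first identifies $DM_{MW}(k)[1/e]$ with modules over $H\tilde{\mathbb Z}[1/e]$, and then uses $\mathbf 1_{\mathbb Q}\simeq H\tilde{\mathbb Z}_{\mathbb Q}$.

### Previous results

*Motives as modules.* Röndigs–Østvær [RØ] proved $DM(k)\simeq \mathrm{Mod}_{H\mathbb Z}$ in characteristic zero. With $e$ inverted, this was extended to perfect fields by Hoyois–Kelly–Østvær [HKØ], to general correspondences by Garkusha [Ga], and to regular schemes over a field by Cisinski–Déglise [CD15] and Elmanto–Kolderup [EK]. Zhang [Zh] recently treated Voevodsky's motives over all bases, with all residue characteristics inverted. To my knowledge, the integral statement was open even over a field of positive characteristic.

*Rational reconstruction.* The summand $SH(S)_{\mathbb Q,+}$ is Voevodsky's $DM(S,\mathbb Q)$. This is due to Cisinski–Déglise [CD, §16] for excellent geometrically unibranch $S$, and to Zhang [Zh] in general. Déglise–Fasel–Jin–Khan [DFJK] describe all of $SH(S)_{\mathbb Q}$ as modules over the sum of the Beilinson spectrum and a Witt spectrum. Their description does not use correspondences. In a different direction, the ∞-category of framed correspondences recovers $SH(S)$ over any base [Ho21].

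### New results

Definition 3.2 introduces *categories of correspondences with finite supports*. They include Voevodsky's correspondences, Milnor–Witt correspondences, and Hermitian correspondences. Such a category $\mathcal A$ has a stable category of motives $DM_{\mathcal A}(S)$. Forgetting the transfers on its unit gives a commutative ring spectrum $H_{\mathcal A}\in SH(S)$.

**Theorem A (integral coefficients).** *For every base $S$ and every category $\mathcal A$ of correspondences with finite supports over $S$, the canonical functor*
$$\mathrm{Mod}_{H_{\mathcal A}}(SH(S))\longrightarrow DM_{\mathcal A}(S)$$
*is a symmetric monoidal equivalence. In particular, with integral coefficients:*

1. *$DM_{MW}(k)\simeq\mathrm{Mod}_{H\tilde{\mathbb Z}}(SH(k))$ for every perfect field $k$ of characteristic not 2.*
2. *$DM(S)\simeq \mathrm{Mod}_{H\mathbb Z_S}(SH(S))$ for every $S$, where $H\mathbb Z_S$ is Voevodsky's Eilenberg–Mac Lane spectrum.*

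**Theorem B (arbitrary bases).** *The canonical functor $SH(S)_{\mathbb Q}\to DM_{\mathcal A}(S)$ is a symmetric monoidal equivalence in each of the following cases.*

1. *$S$ is arbitrary and $\mathcal A$ is the category of rational finite Milnor–Witt correspondences of Example 3.5.*
2. *$2$ is invertible on $S$ and $\mathcal A$ is the category of Hermitian correspondences of Example 3.6, tensored with $\mathbb Q$.*
3. *$S$ is the spectrum of a perfect field of characteristic not 2 and $\mathcal A$ is the Calmès–Fasel category, tensored with $\mathbb Q$.*

Case 1 allows singular bases and mixed characteristic. Case 2 proves, over all $\mathbb Z[1/2]$-bases, the equivalence predicted over fields in [Ga, §7]. Case 3 recovers Garkusha's theorem. All three follow from one criterion, Theorem 5.3.

**Theorem C (denominators).** *Let $k$ be an infinite perfect field of characteristic not 2. Let $U,X$ be smooth $k$-schemes, $d=\dim U$, and $m,n\in\mathbb Z$. For a prime $\ell$ put $c(\ell)=\max(1,\ell-2)$. After localization at $\ell$, the map*
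$$[\Sigma^mU_+,\ \mathbb G_m^{\wedge n}\wedge X_+]_{SH(k)}\longrightarrow \mathrm{Hom}_{DM_{MW}(k)}\big(M(U)[m],\,M(X)(n)[n]\big)$$
*is bijective if $m+d<c(\ell)$ and surjective if $m+d=c(\ell)$. For every $\ell$ there is a case with $m+d=c(\ell)$ in which it is not injective.*

*In particular, the map is bijective if $m+d\le0$, and otherwise becomes bijective after inverting $(m+d+2)!$.*

Theorem C is an application of Theorem A and the Hopkins–Morel isomorphism. At $\ell=\operatorname{char}k$, that isomorphism is taken from the recent preprint of Bachmann–Hopkins [BH]. Nothing else in this paper depends on that preprint. We do not claim that $H\mathbb Z_S$ is integrally stable under base change.

### Method

As in [RØ], Theorem A reduces to showing that an assembly map is a stable equivalence. The earlier proofs over fields use dualizability of smooth schemes, which is why they invert $e$. We instead resolve the theory of correspondences itself by free theories, one for each finite morphism. For a free theory, the assembly map is the projection map of that finite morphism. This is an equivalence with no dualizability assumption.

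## 2. Preliminaries

### 2.1 Motivic categories

Let $\Lambda$ be $\mathbb Z$ or $\mathbb Q$. Let $Sm_S$ be the category of smooth separated $S$-schemes of finite type, and $\Lambda[X]$ the free presheaf on $X$. The *relations* are the complexes
$$\Lambda[\emptyset],\qquad \Lambda[\mathbb A^1\times X]\to\Lambda[X],\qquad \Lambda[W\times_XX']\to\Lambda[W]\oplus\Lambda[X']\to\Lambda[X],$$
where the last runs over elementary Nisnevich squares.

Let $DA^{\rm eff}(S)$ be the quotient of the derived ∞-category of presheaves of $\Lambda$-modules by the localizing subcategory generated by the relations. We identify it with the subcategory of local objects. Stalks are Nisnevich stalks unless stated otherwise. Stalkwise acyclic complexes vanish in $DA^{\rm eff}(S)$ [MV].

Let $G$ be the reduced summand of $\Lambda[\mathbb G_m]$, and put $DA(S)=DA^{\rm eff}(S)[G^{-1}]$. This is the category of modules in $SH(S)$ over the ordinary Eilenberg–Mac Lane spectrum of $\Lambda$. For $\Lambda=\mathbb Q$ it is $SH(S)_{\mathbb Q}$.

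For a functor $h$ from $Sm_S$ to presheaves, let $h(X\{n\})$ be the summand of $h(X\times\mathbb G_m^n)$ cut out by $\prod_j(1-e_j)$. Here $e_j$ sets the $j$-th coordinate to 1.

### 2.2 Prespectra

Let $\mathcal C$ be a presentable stable category tensored over $DA^{\rm eff}(S)$. Assume that the right adjoint $\Omega$ of $-\otimes G$ preserves colimits. This holds in every case below, since $-\otimes G$ sends compact generators to compact objects.

A *prespectrum* is a sequence $K_n\in\mathcal C$ with maps $K_n\otimes G\to K_{n+1}$. It is a *spectrum* if the adjoint maps are equivalences. Spectrification is given by
$$(LK)_n=\operatorname{colim}_j\Omega^jK_{n+j}.\tag{1}$$
The cyclic permutation of $G^{\otimes3}$ is homotopic to the identity, so the category of spectra is $\mathcal C[G^{-1}]$. See [Hov] and [Ro, Cor. 2.22]. The functor $L$ is linear for the levelwise action of $DA^{\rm eff}(S)$.

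**Lemma 2.1.** *Let $\varphi^*:\mathcal C\to\mathcal D$ be a $DA^{\rm eff}(S)$-linear functor between such categories, with a right adjoint $\varphi_*$ that preserves colimits. Then the stable right adjoint is computed levelwise on all prespectra: $L\varphi_*K\simeq\varphi_*LK$. For $Y\in DA^{\rm eff}(S)$, the stable projection map*
$$Y\otimes\varphi_*LK\to\varphi_*(Y\otimes LK)$$
*is obtained by applying $L$ to the levelwise projection maps.*

*Proof.* By adjunction, $\varphi_*$ commutes with $\Omega$. It preserves colimits, so it commutes with (1). The resulting equivalence is the mate of the equivalence of linear functors $L\varphi^*\simeq\varphi^*L$. Projection maps are the mates of the linearity constraints of $\varphi^*$. The last assertion follows because mates are compatible with pasting. ∎

### 2.3 Results used

The transposition of $G\otimes G$ splits $SH(S)_{\mathbb Q}$ into a *plus part*, where it acts by $-1$, and a *minus part*, where it acts by $+1$. Write $S_r$ for the real spectrum of $S$.

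**(F1)** If $p:Z\to V$ is finite, then $p_*:DA(Z)\to DA(V)$ satisfies the projection formula and commutes with arbitrary base change. Pullback along a nilpotent closed immersion is an equivalence. See [Ay] and [CD, Thm. 2.4.50, Prop. 2.3.6].

**(F2)** Étale sheafification identifies $SH(S)_{\mathbb Q,+}$ with rational étale motives [CD, Thms. 16.2.13, 16.2.18]. Pullbacks to algebraically closed fields are jointly conservative on this category.

For the second assertion, pullbacks to residue fields are jointly conservative by [BHo, Prop. B.3]. Over a field, use invariance under purely inseparable extensions, Galois descent and continuity [CD, §14.3]. They show that passage to the algebraic closure is injective on maps out of compact objects.

**(F3)** The category $SH(S)_{\mathbb Q,-}$ is the real étale localization of $SH(S)_{\mathbb Q}$. It is equivalent to $D(S_r,\mathbb Q)$, compatibly with pullback. Over $\mathbb R$ the equivalence is given by the homology of real points. See [Ba, Thm. 35 and the sections following it]. In particular, pullbacks to real closed fields are jointly conservative on the minus part.

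## 3. Correspondences with finite supports

A *finite pair* $Z/U$ is a finite morphism $p:Z\to U$ with $U\in Sm_S$. The scheme $Z$ may be singular, nonreduced, or not flat over $U$. A morphism $Z/U\to Z'/U'$ consists of an $S$-morphism $U'\to U$ and a $U'$-morphism $Z\times_UU'\to Z'$.

**Definition 3.1.** A *coefficient system* is a functor $B$ from finite pairs to $\Lambda$-modules such that
$$B(Z/U)\oplus B(Z'/U)\to B(Z\sqcup Z'/U)$$
is always bijective.

Thus $B$ has push-forwards in $Z$ and compatible pullbacks in $U$, and $B(\emptyset/U)=0$. Coefficient systems form an abelian category, with kernels, cokernels and sums computed objectwise.

For $X\in Sm_S$ define a presheaf on $Sm_S$ by
$$h_B(X)(U)=\operatorname*{colim}_{Z/U,\ g:Z\to X}B(Z/U).$$
The colimit runs over finite $U$-schemes with an $S$-morphism to $X$. We write its elements as $[Z,g,b]$.

Taking scheme-theoretic images shows that the closed subschemes of $U\times X$ finite over $U$ are cofinal. They form a filtered poset. Hence **the functor $B\mapsto h_B(X)$ is exact and preserves sums.**

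There are *assembly maps*
$$\Lambda[Y]\otimes h_B(X)\to h_B(Y\times X),\qquad y\otimes[Z,g,b]\mapsto[Z,(yp,g),b],$$
and likewise with $Y$ on the right. They define prespectra $H_B(X)=(h_B(X\{n\}))_{n\ge0}$ and maps of prespectra
$$\Lambda[Y]\otimes H_B(S)\longrightarrow H_B(Y).\tag{2}$$

**Definition 3.2.** A *category of correspondences with finite supports* over $S$ consists of:

- a $\Lambda$-linear symmetric monoidal category $\mathcal A$;
- a symmetric monoidal functor $\gamma:Sm_S\to\mathcal A$ that is the identity on objects;
- a coefficient system $B$, and isomorphisms $\mathcal A(U,X)\cong h_B(X)(U)$ natural in $U,X\in Sm_S$.

We require that $\mathrm{id}_Y\otimes[Z,g,b]=[Y\times Z,\ \mathrm{id}\times g,\ \mathrm{pr}^*b]$.

This abstracts the constructions of [CF] and [EHKSY, §4].

Let $DM^{\rm eff}_{\mathcal A}(S)$ be the derived category of $\Lambda$-linear presheaves on $\mathcal A$, modulo the images of the relations. Let $DM_{\mathcal A}(S)$ be obtained by inverting $G$. Adding and forgetting transfers gives an adjunction
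$$\gamma^*:DA(S)\rightleftarrows DM_{\mathcal A}(S):\gamma_*$$
with $\gamma^*$ symmetric monoidal. Put $H_{\mathcal A}=\gamma_*\mathbf 1$. In Examples 3.3 and 3.4 these are the usual categories and spectra of [CD] and [MW].

**Example 3.3 (Voevodsky's correspondences).** Let $B(Z/U)$ be the group of universally integral relative cycles of dimension zero on $Z/U$, with its push-forwards and base changes ([SV], [CD, §9.1]). By definition, $h_B(X)(U)$ is the group of finite correspondences from $U$ to $X$.

**Example 3.4 (Calmès–Fasel correspondences).** Let $k$ be perfect of characteristic not 2. For a finite pair $Z/U$, the sheaf $p_*\mathcal O_Z$ is a quotient of a vector bundle. So $Z$ is closed in a smooth $U$-scheme $P$, say of relative dimension $d$. Put
$$B(Z/U)=\widetilde{CH}{}^d_Z(P,\omega_{P/U}),$$
with the usual graded conventions for determinant lines.

The Rost–Schmid complex identifies this with the group of elements with vanishing residues in
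$$\bigoplus_zGW\big(k(z),\ \omega_{k(z)/k}\otimes\omega_{U/k}^\vee\big),$$
where $z$ runs over the points of $Z$ above generic points of $U$. This description does not involve $P$. Transfers along finite field extensions define the push-forwards.

Define pullbacks using $P$. Given $Z\to Z'$ with $Z\subset P$ and $Z'\subset P'$, embed $Z$ in $P\times_UP'$. Apply the base change formula with supports [CF, Prop. 3.2 and the remarks following it] to the two smooth projections. It shows that pullbacks are independent of $P$ and commute with push-forwards.

Taking $P=U\times X$ gives $h_B(X)(U)=\widetilde{\mathrm{Cor}}_k(U,X)$. Composition with a graph is pullback or push-forward, and $\mathrm{id}_Y\otimes\alpha$ is the push-forward of $\mathrm{pr}^*\alpha$ along the diagonal of $Y$ [CF, §4]. So Definition 3.2 is satisfied.

**Example 3.5 (rational Milnor–Witt correspondences over any base).** Rationally, a quadratic form is determined by its rank and signatures. Accordingly, put
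$$B(Z/U)=\mathrm{Hom}_{U_{\text{ét}}}(p_*\mathbb Q,\mathbb Q)\times\mathrm{Hom}_{U_r}(p_*\mathbb Q,\mathbb Q).$$
Its elements are pairs of *traces*. Étale traces of this kind go back to SGA 4, XVII, §6.2.

Finite direct images commute with base change in both topologies; see [Sch, §16] for the real case. This defines pullbacks. Push-forward along $Z\to Z'$ is precomposition with $p'_*\mathbb Q\to p_*\mathbb Q$.

A trace is determined by its stalks. So $b\in B(Z/U)$ is determined by *weights* $b(z)\in\mathbb Q$, where $z\in Z(F)$ and $F$ is algebraically closed or real closed.

Define the composite of $[Z,g,b]:U\to X$ and $[Z',g',b']:X\to Y$ to be
$$[Z\times_XZ',\ g'\circ\mathrm{pr},\ b\circ p_*(g^*b')].$$
Define tensor products by composing the pulled-back traces along $Z\times Z'\to Z\times U'\to U\times U'$. Put $\gamma(f)=[U,f,\mathrm{id}]$.

For each $F$ as above, $[Z,g,b]$ induces a linear map
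$$\mathbb Q[U(F)]\to\mathbb Q[X(F)],\qquad u\mapsto\sum_{z\in Z(F),\ pz=u}b(z)\,g(z).$$
These maps determine the correspondence, as one sees by taking $Z\subset U\times X$. Our operations become composition and tensor product of linear maps. Hence they are well defined and satisfy Definition 3.2.

For regular $S$, Proposition 5.4 identifies the morphism groups with rational Chow–Witt groups with finite supports.

**Example 3.6 (Hermitian correspondences).** Suppose 2 is invertible on $S$. Consider pairs $(M,\phi)$, where $M$ is a coherent $\mathcal O_Z$-module that is locally free over $U$. Here $\phi$ is a nondegenerate symmetric $\mathcal O_U$-bilinear form with $\phi(ax,y)=\phi(x,ay)$ for $a\in\mathcal O_Z$. Let $B(Z/U)$ be the Grothendieck group of such pairs under orthogonal sum.

The composite of $(M,\phi)$ and $(M',\phi')$ is $M\otimes_{\mathcal O_X}M'$ on $Z\times_XZ'$, with the form
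$$(x\otimes x',\,y\otimes y')\mapsto\phi\big(x,\ g^*\phi'(x',y')\,y\big).$$
The tensor product is the external one. The associativity and symmetry isomorphisms for tensor products of modules are isometries, which gives the axioms. This is the direct-sum version of Druzhinin's $GW$-correspondences [Dr]. Omitting the forms gives $K_0^\oplus$-correspondences.

## 4. Proof of Theorem A

### 4.1 Free coefficient systems

For $S$-schemes $X$ and $W$, with $W$ noetherian, put
$$\Lambda\langle X\rangle(W)=\bigoplus_{C\in\pi_0(W)}\Lambda[\mathrm{Hom}_S(C,X)].$$
This is a presheaf in $W$ that sends finite disjoint unions to products. It has the same stalks as $\Lambda[X]$.

For a finite pair $Z/U$ define
$$P_{Z/U}(Z'/V)=\bigoplus_{u:V\to U}\ \bigoplus_{C\in\pi_0(Z\times_UV)}\Lambda[\mathrm{Hom}_V(C,Z')].$$
Push-forward is composition. Pullback along $V'\to V$ sends a generator to the sum of its restrictions to the components of $C\times_VV'$. Since each $C$ is connected, $P_{Z/U}$ is a coefficient system. Since each $C$ is finite over $V$,
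$$h_{P_{Z/U}}(X)(V)=\bigoplus_{u:V\to U}\Lambda\langle X\rangle(Z\times_UV).\tag{3}$$

**Lemma 4.1.** *Every coefficient system $B$ has a resolution $\cdots\to P_1\to P_0\to B\to0$ by sums of systems $P_{Z/U}$.*

*Proof.* Let $b\in B(Z/U)$. For $u:V\to U$, additivity gives a unique decomposition $u^*b=\sum_Cb_{u,C}$ with $b_{u,C}\in B(C/V)$. Send the generator $(u,C,f:C\to Z')$ to $f_*b_{u,C}$.

This commutes with push-forwards by construction, and with pullbacks by uniqueness of the decomposition. It therefore defines a map $P_{Z/U}\to B$. This map sends $\sum_{C\in\pi_0Z}(\mathrm{id},C,C\subset Z)$ to $b$.

Summing over all $Z/U$ and $b$ gives a surjection $P_0\to B$. Repeat with its kernel. ∎

We use the lemma in the following form.

**Resolution principle.** *Let $T$ be an exact, sum-preserving functor from coefficient systems to prespectra of complexes of presheaves. If every $T(P_{Z/U})$ vanishes in $DA(S)$, then so does every $T(B)$.*

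Indeed, $T(B)$ is levelwise quasi-isomorphic to the direct-sum total complex of $T(P_\bullet)$. That complex is a sequential colimit of finite extensions of shifts of the $T(P_j)$. The same argument applies to the vanishing of plus parts, of minus parts, or of stalks.

### 4.2 Finite direct images

For a finite morphism $p:Z\to V$, write
$$D_X(W)=\Lambda\langle X\rangle(Z\times_VW),\qquad W\in Sm_V.$$
These presheaves have assembly maps, defined as before.

**Lemma 4.2.** *For $Y\in Sm_S$, the prespectrum $(D_{Y\{n\}})_n$ represents $p_*p^*Y_V$ in $DA(V)$. The assembly map*
$$\Lambda[Y_V]\otimes(D_{S\{n\}})_n\to(D_{Y\{n\}})_n$$
*is an equivalence in $DA(V)$.*

*Proof.* We first recall the argument of [MV] that $p_*$ preserves effective motivic equivalences.

A finite scheme over a henselian local scheme is a finite disjoint union of henselian local schemes. Let $\mathcal F$ be a presheaf on $Sm_Z$ sending finite disjoint unions to products. Then the stalk of $p_*\mathcal F$ at $w\in W$ is the sum of the stalks of $\mathcal F$ at the points of $Z\times_VW$ above $w$.

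It follows that $p_*$ commutes with sheafification of such presheaves, and is exact and sum-preserving on sheaves. It also preserves elementary $\mathbb A^1$-homotopies, through the map
$$\Lambda[\mathbb A^1]\otimes p_*\mathcal F\to p_*(\Lambda[\mathbb A^1]\otimes\mathcal F).$$
The $\mathbb A^1$-relations are cones of $\mathbb A^1$-homotopy equivalences. So $p_*$ on complexes of sheaves preserves motivic equivalences.

Consequently the right adjoint $p_*:DA^{\rm eff}(Z)\to DA^{\rm eff}(V)$ preserves colimits and sends $X_Z$ to $D_X$. Its projection maps are the assembly maps.

Lemma 2.1 now gives the first assertion. It also identifies the map in the statement with $Y_V\otimes p_*\mathbf 1\to p_*p^*Y_V$. This is an equivalence by (F1). ∎

### 4.3 Summing over maps to $U$

Fix $U\in Sm_S$. Let $\mathcal U$ be the category of pairs $(V,u)$ with $V\in Sm_S$ and $u:V\to U$ an arbitrary $S$-morphism. For a presheaf $K$ on $\mathcal U$, put
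$$\Big(\int K\Big)(V)=\bigoplus_{u:V\to U}K(V,u).$$
For $(V,u)\in\mathcal U$, let $K|_V$ be the restriction of $K$ along $Sm_V\to\mathcal U$.

Both operations are exact and commute with tensoring by $\Lambda[Y]$ for $Y\in Sm_S$. They therefore extend to prespectra of complexes.

**Lemma 4.3.** *Let $K$ be a prespectrum of complexes of presheaves on $\mathcal U$. If $K|_V$ vanishes in $DA(V)$ for every $(V,u)\in\mathcal U$, then $\int K$ vanishes in $DA(S)$. For $\Lambda=\mathbb Q$, the same holds separately for plus parts and for minus parts.*

*Proof.* Define $DA^{\rm eff}(\mathcal U)$ using the relations of §2.1 for objects of $\mathcal U$. Restriction to $Sm_V$ preserves colimits of complexes, preserves local objects, and commutes with $\Omega$.

It also sends each relation to zero in $DA^{\rm eff}(V)$:

- The relation for $\emptyset$ has zero stalks.
- An $\mathbb A^1$-relation restricts to a complex $\Lambda[\mathbb A^1]\otimes\mathcal F\to\mathcal F$.
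- The points of a Nisnevich square in a henselian local $U$-scheme form a pushout square of sets along an injection. So a Nisnevich relation restricts to a stalkwise acyclic complex.

Thus restriction commutes with motivic localization and, by (1), with $L$. The hypothesis gives $(LK)|_V=0$ for all $(V,u)$. Evaluating at $V$ shows that $LK=0$.

The functor $\int$ is left adjoint to restriction $j^*$ along $\mathcal U\to Sm_S$. The functor $j^*$ preserves local objects and commutes with $\Omega$. So for every spectrum $E$ over $S$,
$$\mathrm{map}\Big(\int K,E\Big)=\mathrm{map}(K,j^*E)=\mathrm{map}(LK,j^*E)=0.$$

For the last assertion, split the presheaf $G\otimes G$ into the eigenspaces $G_+$ and $G_-$ of the transposition, with eigenvalues $-1$ and $+1$. Over any base, $G_\pm\otimes E\simeq G^{\otimes2}\otimes E_\pm$. Apply the first assertion to $G_\pm\otimes K$. ∎

### 4.4 The assembly theorem

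**Proposition 4.4.** *Let $B$ be any coefficient system.*

1. *Applying $h_B$ to a relation gives a complex that vanishes in $DA^{\rm eff}(S)$.*
2. *For every $Y\in Sm_S$, the assembly map (2) is an equivalence in $DA(S)$.*

*Proof.* (1) We have $h_B(\emptyset)=0$. Assembly and multiplication on $\mathbb A^1$ show that $h_B(\mathbb A^1\times X)\to h_B(X)$ is an $\mathbb A^1$-homotopy equivalence.

For a Nisnevich square, the resolution principle reduces us to $B=P_{Z/U}$. By (3), the stalk of $h_B(X)$ at a henselian local scheme $O$ is
$$\bigoplus_{u:O\to U}\ \bigoplus_{C\in\pi_0(Z\times_UO)}\Lambda[X(C)].$$
Each $C$ is henselian local, so the complex is stalkwise acyclic.

(2) Apply the resolution principle to the cone of (2). We may then assume $B=P_{Z/U}$. By (3), this cone is $\int K$ for a prespectrum $K$ on $\mathcal U$. Its restriction $K|_V$ is the cone of the assembly map of Lemma 4.2 for the finite morphism $Z\times_UV\to V$. Lemmas 4.2 and 4.3 finish the proof. ∎

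*Proof of Theorem A.* On complexes of presheaves, forgetting transfers preserves colimits and local objects. By Proposition 4.4(1), it also preserves motivic equivalences. So the effective functor $\gamma_*$ preserves colimits, and $\gamma_*\gamma^*X=h_B(X)$.

Its projection map sends $y\otimes\alpha$ to $(\mathrm{id}_Y\otimes\alpha)\circ\gamma(y,\mathrm{id})$. By Definition 3.2 this is the assembly map. Lemma 2.1 therefore shows that $H_B(S)$ represents $H_{\mathcal A}$, and that (2) represents the stable projection map
$$E\otimes H_{\mathcal A}\longrightarrow\gamma_*\gamma^*E\tag{4}$$
for $E=Y$. By Proposition 4.4(2), the map (4) is an equivalence for $E=Y$.

The stable functor $\gamma^*$ sends the compact generators $Y\otimes G^{\otimes n}$, $n\in\mathbb Z$, to compact generators. So $\gamma_*$ is conservative and preserves colimits. It also commutes with tensoring by the invertible object $G$. Hence (4) is an equivalence for all $E$.

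Consider the induced adjunction
$$\mathrm{Mod}_{H_{\mathcal A}}(DA(S))\rightleftarrows DM_{\mathcal A}(S).$$
Both functors preserve colimits, and the unit on a free module is (4). So the left adjoint is fully faithful. The right adjoint is conservative, so the adjunction is an equivalence. The left adjoint is symmetric monoidal.

Finally, $\mathrm{Mod}_{H_{\mathcal A}}(DA(S))=\mathrm{Mod}_{H_{\mathcal A}}(SH(S))$. Examples 3.3 and 3.4 give the two special cases. ∎

## 5. Proof of Theorem B

In this section $\Lambda=\mathbb Q$. Write $U[i]=U\times\operatorname{Spec}\mathbb Z[i]$, with its conjugation action of $C_2$. For a coefficient system $B$ define presheaves
$$B_0(U)=B(U/U)=h_B(S)(U),\qquad B_1(U)=B(U[i]/U).$$
Push-forward gives a map $t:(B_1)_{C_2}\to B_0$ from the coinvariants. We shall compute $H_B(S)$ from $t$ alone.

**Lemma 5.1.** *Let $p:Z\to V$ be finite, and let $X$ be an $S$-scheme with $X_V$ finite étale over $V$. The formation of $D_X\in DA^{\rm eff}(V)$ commutes with pullback along any $x:\operatorname{Spec}F\to V$, where $F$ is a field.*

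*Proof.* The formula for $D_X$ makes sense on all noetherian $V$-schemes. Let $\mathcal F_W$ be the associated sheaf on the small Nisnevich site of such a scheme $f:W\to V$. We claim that $f^*\mathcal F_V\to\mathcal F_W$ is an isomorphism.

Let $w\in W$ lie over $v$, and let $k'$ be the separable closure of $\kappa(v)$ in $\kappa(w)$. An étale scheme has the same points in a henselian local ring as in its residue field. So the map on stalks at $w$ is
$$\mathbb Q\langle X\rangle(Z_{k'})\to\mathbb Q\langle X\rangle(Z_{\kappa(w)}).$$
For a noetherian $V$-scheme $T$, the space $\mathbb Q\langle X\rangle(T)$ has as a basis the components of $X_T$ that have degree one over a component of $T$. Since $\operatorname{Spec}\kappa(w)$ is geometrically connected over $k'$, this base change preserves components and degrees. This proves the claim.

Thus the sheaf associated with $D_X$ on $Sm_V$ is the inverse image of $\mathcal F_V$. Its counterpart on $Sm_F$ is the inverse image of $x^*\mathcal F_V$. Inverse image from the small site is exact and commutes with derived pullback, as one checks on representables. ∎

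**Proposition 5.2.** *For every coefficient system $B$:*

1. *The assembly map $\Sigma^\infty B_0\to H_B(S)$ is an equivalence on plus parts.*
2. *On minus parts it fits into a cofibre sequence*
$$\Sigma^\infty(B_1)_{C_2}\xrightarrow{\ t\ }\Sigma^\infty B_0\longrightarrow H_B(S).$$

*Proof.* **Step 1: a square.** Let $R=\{x^2+y^2\ne0\}\subset\mathbb A^2$, so that $R(U)=\mathbb G_m(U[i])$. Let $G'$ be the reduced summand of $\mathbb Q[R]$. The inclusion $\mathbb G_m\subset R$ gives a map $G\to G'$, and hence a prespectrum $J=(G'^{\otimes n})_n$.

Consider the following square of prespectra, written at level $n$:
$$\begin{array}{ccc}
(B_1)_{C_2}\otimes G^{\otimes n}&\xrightarrow{\ t\ }&B_0\otimes G^{\otimes n}\\
\downarrow&&\downarrow\\
(B_1\otimes G'^{\otimes n})_{C_2}&\longrightarrow&h_B(S\{n\}).
\end{array}\tag{5}$$
The bottom map is induced by $b\otimes g\mapsto[U[i],g,b]$, for $g:U[i]\to\mathbb G_m^n$. The identifications in the colimit defining $h_B$ show that this map factors through the coinvariants and that the square commutes. Each corner is an exact, sum-preserving functor of $B$.

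**Step 2: the lower left corner has zero minus part.** The map $G\to G'$ is defined over $\mathbb Z$, whose real spectrum is a point. By (F3), its minus part is the map on reduced rational chains induced by $\mathbb R^\times\subset\mathbb C^\times$. This is a map $\mathbb Q\to\mathbb Q[1]$ in $D(\mathbb Q)$, so it is zero.

Thus all transition maps in $LJ=\operatorname{colim}_nG'^{\otimes n}\otimes G^{\otimes-n}$ vanish on minus parts, and $(LJ)_-=0$. The lower left corner of (5) is a direct summand of $B_1\otimes J$, so its minus part vanishes too.

It remains to prove two statements:

- **(+)** The right vertical map of (5) is an equivalence on plus parts.
- **(−)** The total complex of (5) has zero minus part.

**Step 3: reduction to fields.** By the resolution principle and Lemma 4.3, it suffices to prove (+) and (−) for the following square, attached to an arbitrary finite morphism $p:Z\to V$:
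$$\begin{array}{ccc}
(D_{S[i]})_{C_2}\otimes G^{\otimes n}&\longrightarrow&D_S\otimes G^{\otimes n}\\
\downarrow&&\downarrow\\
(D_{S[i]}\otimes G'^{\otimes n})_{C_2}&\longrightarrow&D_{S\{n\}}.
\end{array}\tag{6}$$
By (F2) and (F3), we may check these after pullback along $x:\operatorname{Spec}F\to V$. Here $F$ is algebraically closed for (+) and real closed for (−). For (−) we may first replace $V$ by $V[1/2]$, so that $V[i]$ is étale over $V$.

The square (6) is defined on all noetherian $V$-schemes. This gives a map from its pullback along $x$ to the square for $Z_F\to\operatorname{Spec}F$.

By Lemma 4.2, on the lower right corner this is the exchange map $x^*p_*\mathbf 1\to p_{F*}\mathbf 1$. It is an equivalence by (F1). On the other corners in question it is an equivalence by Lemma 5.1. So we may assume $V=\operatorname{Spec}F$.

**Step 4: the case of a field.** The square (6) is a direct sum over the components of $Z$. Replacing $Z$ by $Z_{\rm red}$ does not change the corners in question. For the lower right corner this is (F1), and for the others it is clear. So $Z$ is $\operatorname{Spec}F$ or, when $F$ is real closed, $\operatorname{Spec}F[i]$.

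If $Z=\operatorname{Spec}F$, the right vertical map is the identity of $\mathbf 1$. This proves (+). If moreover $F$ is real closed, the upper left corner is a summand of the motive of $\operatorname{Spec}F[i]$. Both left corners then have zero minus part, which proves (−) in this case.

If $Z=\operatorname{Spec}F[i]$, then $D_{S[i]}=D_S\otimes\mathbb Q[C_2]$, so the top map is an isomorphism. The lower right corner is $p_*\mathbf 1$, whose minus part vanishes by (F3). Together with Step 2 this proves (−). ∎

**Theorem 5.3 (recognition criterion).** *Let $\mathcal A$ be a $\mathbb Q$-linear category of correspondences with finite supports over $S$. Let $1:\mathbb Q\to B_0$ be given by $\mathrm{id}_S$. Suppose that*

- *(a) $1:\mathbb Q\to B_0$ is an isomorphism on étale stalks;*
- *(b) $(1,t):\mathbb Q\oplus(B_1)_{C_2}\to B_0$ is an isomorphism on real étale stalks.*

*Then $\gamma^*:SH(S)_{\mathbb Q}\to DM_{\mathcal A}(S)$ is a symmetric monoidal equivalence.*

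*Proof.* By Theorem A, it suffices to show that the unit $\mathbf 1\to H_{\mathcal A}$ is an equivalence. The unit is the composite
$$\Sigma^\infty\mathbb Q\to\Sigma^\infty B_0\to H_B(S).$$
On plus parts, the first map is an equivalence by (a) and (F2), and the second by Proposition 5.2(1).

On minus parts, (b) and (F3) identify $\Sigma^\infty\mathbb Q$ with the cofibre of $t$. By Proposition 5.2(2), that cofibre is $H_B(S)$. ∎

*Proof of Theorem B.* Étale stalks are taken at strictly henselian local rings. Real étale stalks are taken at henselian local rings with real closed residue field [Sch].

In case 1, $B_0(U)=H^0(U_{\text{ét}},\mathbb Q)\times H^0(U_r,\mathbb Q)$. Étale locally $-1$ is a sum of squares, so the real spectrum is empty. This gives (a). At a real étale stalk, $B_0=\mathbb Q^2$ and $B_1=\mathbb Q$ with trivial action. We have $1=(1,1)$ and $t(1)=(2,0)$, which gives (b).

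In cases 2 and 3, the stalks of $B_0$ and $B_1$ at a ring $O$ are $GW(O)_{\mathbb Q}$ and $GW(O[i])_{\mathbb Q}$, and $t$ is the trace transfer. In case 3 this uses purity for Witt groups [OP].

A henselian local ring containing $1/2$ has the same Grothendieck–Witt group as its residue field. In the strictly henselian case this group is $\mathbb Z$, which gives (a). In the real closed case it has basis $\langle1\rangle$ and $\langle1,-1\rangle$. The generator of $GW(O[i])=\mathbb Z$ transfers to $\langle2,-2\rangle=\langle1,-1\rangle$, which gives (b). ∎

The next proposition justifies the name of Example 3.5. It is not used in the proofs of the theorems.

**Proposition 5.4.** *Let $S$ be regular and let $B$ be as in Example 3.5. Then*
$$B(Z/U)\cong[p_*\mathbf 1_Z,\mathbf 1_U]_{SH(U)_{\mathbb Q}}\cong\widetilde{CH}_{\delta=0}(Z)\otimes\mathbb Q,$$
*where $\delta$ is the dimension function induced by $-\mathrm{codim}_U$. Composition of traces corresponds to the composition product of the bivariant theory.*

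*Proof.* The functors $D(U_{\text{ét}},\mathbb Q)\to SH(U)_{\mathbb Q,+}$ and $D(U_r,\mathbb Q)\to SH(U)_{\mathbb Q,-}$ commute with pullback. The second is an equivalence, so it commutes with direct images. The first commutes with finite direct images: by (F1) and (F2) this can be checked over algebraically closed fields, where it is clear.

For connected $U'$ étale over $U$, both $H^j_{\text{ét}}(U',\mathbb Q)$ and
$$[\mathbf 1,\mathbf 1[j]]_{SH(U')_{\mathbb Q,+}}=K_{-j}(U')^{(0)}_{\mathbb Q}$$
are $\mathbb Q$ for $j=0$ and vanish otherwise [CD, Cor. 14.2.14]. So the first functor is bijective on maps into $\mathbb Q$.

This gives the first isomorphism and its compatibility with composition. The second isomorphism is [DFJK, Cor. C(VI)]. ∎

Over a regular base, Example 3.5 is therefore given by the Calmès–Fasel formula tensored with $\mathbb Q$, with composition as in [EHKSY, §4].

## 6. Proof of Theorem C

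Connectivity refers to Morel's homotopy $t$-structure on $SH(k)$ [Mo]. It is compatible with tensor products, and $\Sigma^{2j,j}$ raises connectivity by $j$. We use three known results.

- $H\tilde{\mathbb Z}$ is the zeroth truncation of $\mathbf 1$ in the effective homotopy $t$-structure [BF]. Hence $N=\mathrm{fib}(\mathbf 1\to H\tilde{\mathbb Z})$ is 1-connective.
- After inverting 2, $H\tilde{\mathbb Z}_+\simeq H\mathbb Z[1/2]$. Also, $H\tilde{\mathbb Z}_-$ is the tensor product of $\mathbf 1_-$ with the ordinary Eilenberg–Mac Lane spectrum of $\mathbb Z$ [Ga, §4, Prop. 4.1].
- The Hopkins–Morel map $MGL/(a_1,a_2,\dots)\to H\mathbb Z$ is an $\ell$-local equivalence, where the $a_j$ are polynomial generators of the Lazard ring. This is [Ho15] for $\ell\ne\operatorname{char}k$, and [BH, Thm. 7.2] in general.

**Proposition 6.1.** *The spectrum $N_{(\ell)}$ is $c(\ell)$-connective. For odd $\ell$, its homotopy module in degree $\ell-2$ is that of $\Sigma^{2\ell-3,\ell-1}H\mathbb Z/\ell$.*

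*Proof.* The case $\ell=2$ is the first result above. Let $\ell$ be odd, localize everything at $\ell$, and put $q=\ell-1$.

The spectrum $N_-$ is $\mathbf 1_-$ tensored with the fibre of the topological Hurewicz map from the sphere to $\mathbb Z$. By Serre's theorem it is $(2\ell-3)$-connective, so it does not contribute in degrees $\le\ell-2$.

It remains to study $C=\Sigma N_+=\mathrm{cofib}(\mathbf 1_+\to H\mathbb Z)$. If $C$ is $j$-connective, then
$$C\to H\tilde{\mathbb Z}\otimes C=H\mathbb Z\otimes C$$
has $(j+1)$-connective fibre $N\otimes C$. So it induces an isomorphism on $j$-th homotopy modules. Since $C$ is connective, induction reduces the problem to computing $H\mathbb Z\otimes C$ in degrees $\le q$.

We have $H\mathbb Z\otimes MGL=H\mathbb Z[b_1,b_2,\dots]$, with $b_j$ in bidegree $(2j,j)$. The Hurewicz images of the $a_j$ are the classical ones [Ho15, §6]. Modulo decomposables, $a_j$ is a unit multiple of $b_j$ for $j<q$, and $a_q$ is a unit multiple of $\ell b_q$.

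Put $M=MGL/(a_1,\dots,a_{q-1})$. It follows that $H\mathbb Z\otimes M=H\mathbb Z[b_q,b_{q+1},\dots]$, and that $a_q$ maps to a unit multiple of $\ell b_q$ there.

By Hopkins–Morel, the cofibre of $M/a_q\to H\mathbb Z$ is $(q+2)$-connective. So in degrees $\le q$, the spectrum $H\mathbb Z\otimes C$ agrees with the cofibre of
$$\Sigma^{2q,q}H\mathbb Z\otimes M\xrightarrow{\ a_q\ }(H\mathbb Z\otimes M)/H\mathbb Z.$$
Source and target are each the sum of $\Sigma^{2q,q}H\mathbb Z$ and a $(q+1)$-connective spectrum. On the bottom summands the map is a unit multiple of $\ell$. Hence $H\mathbb Z\otimes C$ is $q$-connective, with $q$-th homotopy module that of $\Sigma^{2q,q}H\mathbb Z/\ell$. ∎

*Proof of Theorem C.* By Theorem A, the map in question is obtained by applying $[\Sigma^mU_+,-]$ to
$$\mathbb G_m^{\wedge n}\wedge X_+\to H\tilde{\mathbb Z}\wedge\mathbb G_m^{\wedge n}\wedge X_+.$$
The $\ell$-localized fibre $E$ of this map is $c(\ell)$-connective by Proposition 6.1. The Nisnevich cohomological dimension of $U$ is at most $d$. Hence $[\Sigma^jU_+,E]=0$ when $j+d<c(\ell)$. The long exact sequence gives the asserted bijectivity and surjectivity.

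For sharpness take $U=X=\operatorname{Spec}k$.

If $\ell$ is odd, take $m=\ell-2$ and $n=1-\ell$. By Proposition 6.1, $[\Sigma^m\mathbf 1,E]=\mathbb Z/\ell$, and this group lies in the plus part. Motivic cohomology vanishes in negative weights, so the long exact sequence identifies this group with the kernel.

If $\ell=2$, take $m=1$ and $n=0$. The topological Hopf element has order 2 in $SH(k)$, because it maps to $-1\ne1$ in $K_1(k)$. It vanishes in the $\mathbb Z$-linear category $DM_{MW}(k)$.

Finally, $c(\ell)\ge1$ for all $\ell$, and every prime $\ell>m+d+2$ satisfies $m+d<c(\ell)$. This gives the last assertion. ∎
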